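\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\Isom}{\underline{\mathrm{Isom}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
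\DeclareMathOperator{\KS}{KS}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{keylem}{Key Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Full level structures in towers]{Full level structures in towers: a converse to Drinfeld's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Shimura variety of Hodge type can have a finite flat tower of integral models with full level $p^n$ structure only if it is a ball quotient of Drinfeld type at $p$. In all other cases, starting from any model that contains the special points, no finite model of high level is regular, or even log regular.
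\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
Let $(G,\cD)$ be a Shimura datum of Hodge type and of dimension $d\ge 1$. Choose an embedding $G\subset \mathrm{GSp}(V_\Q)$ and a lattice $V_\Z$ on which the symplectic form is integral. Fix a prime $p$, an embedding $\bar\Q\subset\bar\Q_p$, and a finite extension $k$ of $\Q_p$ containing the reflex field. Put $\Lambda=V_\Z\otimes\Z_p$ and $V=\Lambda[1/p]$.

Let $K^p$ be a neat level away from $p$ and let $K\subset G(\Q_p)$ be a compact open subgroup, both preserving the lattice. Let $K_n$ be the group of elements of $G(\Q_p)\cap\mathrm{GL}(\Lambda)$ that are trivial modulo $p^n$. We only consider those $n\ge2$ for which $K_n\subset K$. Write $X$ and $X_n$ for the Shimura varieties over $k$ of levels $KK^p$ and $K_nK^p$. There is a universal abelian scheme $A$ on $X$, and on $X_n$ it has a full level structure
$$
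\eta_n:\Lambda/p^n\Lambda\xrightarrow{\sim} A[p^n].
$$

By a \emph{model} of $X$ we mean a flat separated $\sO_k$-scheme $\X$ of finite type with generic fiber $X$, together with an abelian scheme $\cA$ extending $A$, such that every special point of $X$ extends to an $\sO_{\bar k}$-point of $\X$. Abelian varieties with complex multiplication have potentially good reduction, so the last condition holds if $\X$ is proper over the integral Siegel moduli scheme. The usual hyperspecial and parahoric models are examples, and so are all their blow-ups in the special fiber.

A \emph{model of level $n$} over $\X$ is a finite $\X$-scheme $\X_n$, flat over $\sO_k$ and with generic fiber $X_n$, on which $\eta_n$ extends to a homomorphism $\Lambda/p^n\Lambda\to\cA[p^n]$. The two extreme examples are the closure of $X_n$ in $\uHom_\X(\Lambda,\cA[p^n])$ and the normalization of $\X$ in $X_n$. For modular curves, Drinfeld level structures give models with two further properties:
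\begin{list}{}{}
\item[1)] The transition maps $\X_{n+1}\to\X_n$ are flat.
\item[2)] Each $\X_n$ is regular.
\end{list}
We ask which Shimura varieties have models with either property, when both $\X$ and the notion of level structure may be chosen freely.

\subsection{Previous results}
Drinfeld \cite{drinfeld} proved 1) and 2) for deformations of one-dimensional formal modules. From this come the models of Katz and Mazur \cite[Theorem 5.1.1]{katz-mazur} for modular curves, and those of Harris and Taylor \cite[Section III.4]{harris-taylor} for certain ball quotients at split primes.

Several definitions have been tried for groups of higher dimension. The one proposed by Katz and Mazur is not flat, by an example of Chai and Norman \cite[Appendix]{chai-norman}. Wake \cite{wake} gave a flat definition for $\mu_p\times\mu_p$, and raised the problem of treating the torsion of general abelian varieties. Guan \cite{guan} extended Wake's definition to squares of Oort--Tate groups. Guan also showed, with an example of Kottwitz and Wake, that no flat definition is functorial for all finite flat group schemes, leaving open the case of truncated $p$-divisible groups. Kottwitz and Wake \cite{kottwitz-wake} defined a flat scheme of points of exact order $p^n$, and remarked that it is not normal outside the Drinfeld case.

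The Drinfeld case also stands out at small levels. It is one of the few parahoric cases with semistable reduction \cite{hpr}. Under some hypotheses, the $\Gamma_1(p)$-type covers of Pappas and Rapoport \cite{pappas-rapoport} are flat only if the datum becomes the Drinfeld case over $\breve\Q_p$; see also Marazza \cite{marazza}. These results concern particular models, or definitions that are functorial in the group scheme. They leave open the possibility that a better model $\X$, perhaps after a blow-up or at a higher starting level, carries a tower with properties 1) and 2).

\subsection{Results}
Let $\mu$ be the Hodge cocharacter, regarded up to conjugacy over $\bar\Q_p$.

\begin{defn}
The datum is of \emph{Drinfeld type} if $\mu$ is non-trivial on exactly one simple factor of $G^{\mathrm{ad}}_{\Q_p}$, this factor is $\Res_{F/\Q_p}\mathrm{PGL}_1(\Delta)$ for a central simple algebra $\Delta$ of degree $d+1$ over a $p$-adic field $F$, and the flag variety of $\mu$ is geometrically $\mathbb{P}^d$.
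\end{defn}

In this case the components of $\cD$ are complex balls. We prove that 1) and 2) fail in every other case, and that much weaker properties fail with them.

\begin{thm}
\label{thm: main}
Suppose that the datum is not of Drinfeld type, and let $\X$ be any model of $X$. There is an integer $c$ with the following property. Let $n\ge c$ and $n'\ge n+c$, and let $f:\X_{n'}\to\X_n$ be an $\X$-morphism of models of levels $n'$ and $n$ that extends $X_{n'}\to X_n$. Then $\sO_{\X_n}$ is not locally a direct summand of $f_*\sO_{\X_{n'}}$. In particular, $f$ is not flat.
\end{thm}

A noetherian ring is a \emph{splinter} if it is a direct summand, as a module, of each of its finite ring extensions. Regular local rings are splinters \cite{andre}. So are log regular local rings, by a theorem of Gabber and Ramero (see \cite[Theorem 2.27]{ins}). Applying the theorem to the normalization of $\X_n$ in $X_{n+c}$ gives the following.

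\begin{cor}
\label{cor: singular}
In the situation of Theorem \ref{thm: main}, every model of level $n\ge c$ over $\X$ has a local ring that is not a splinter. In particular, the normalization of $\X$ in $X_n$ is neither regular nor log regular for any $n\ge c$.
\end{cor}

There is no restriction on $p$ or on the ramification of $G$. The results apply at every prime to Siegel varieties of genus at least $2$, to Hilbert and $\mathrm{GSpin}$ varieties of dimension at least $2$, and to unitary varieties of signature $(a,b)$ with $a,b\ge 2$. They also apply to signature $(d,1)$ with $d\ge2$, over an imaginary quadratic field in which $p$ does not split.

The obstruction is local. To each point $z$ of good reduction we attach a $p$-divisible group $\cH_z$ of dimension $d+1$, whose Tate module is a lattice in the Lie algebra of $G(\Q_p)$ (Section \ref{sec: adjoint}). Let $x\in\X(\sO_{\bar k})$, and let $R$ be the local ring of $\X$ at the specialization of $x$. For a model of level $n$, write $\X_n\times_\X\Spec R=\Spec R_n$. We say that the tower \emph{splits at $x$} if there are morphisms of models $\X_{n'}\to\X_n$ as above, with $n$ and $n'-n$ simultaneously arbitrarily large, such that $R_n\to R_{n'}$ has an $R_n$-linear retraction.

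\begin{thm}
\label{thm: newton}
If the tower splits at $x$, then the Newton polygon of $\cH_z$ is the same for all $z\in X(\bar k)$ sufficiently close to $x$.
\end{thm}

For instance, let $X$ be the Siegel variety of genus $g$. Let $x$ be the $g$-th power of an elliptic curve with complex multiplication and supersingular reduction. The computations of Section \ref{sec: comparison} show that $\cH_x$ has an \'etale part of height $g^2-1$, while $\cH_z$ is isoclinic of positive slope at points $z$ arbitrarily close to $x$. So the tower can split at $x$ only if $g=1$.

\begin{rem}
If $G$ is quasi-split over $\Q_p$, then $\Delta$ is a matrix algebra, and each such adjoint type occurs in a tower satisfying 1) and 2). We do not claim that every datum of Drinfeld type has such a tower. Theorem \ref{thm: main} also does not exclude flatness over $\X$ alone, or regular models that are not finite over a fixed $\X$. See Section \ref{subsec: examples}.
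\end{rem}

\section{The adjoint $p$-divisible group}
\label{sec: adjoint}

Here we define $\cH_y$ and compare it with the fibers of the tower. We fix a complete algebraically closed extension $C$ of $\Cp$, with valuation $v$ normalized by $v(p)=1$. We take $C$ large enough that there are $\tau_1,\dots,\tau_d\in\sO_C$ whose residues are algebraically independent over $\F_p$. Tate twists are trivialized by a choice of roots of unity.

\subsection{Orders}
Let $E$ be a set with $e$ elements. An \emph{order} in $C^E$ is an $\sO_C$-subalgebra $B$ that is free of rank $e$. Let $\nu(B)$ be the valuation of the determinant of a basis of $B$, and put $\delta(B)=2\nu(B)/e$. We use the metric
$$
\dist(B,B')=\inf\{v(u) \mid u\in\sO_C,\ uB\subset B',\ uB'\subset B\}.
$$
By elementary divisors,
\begin{equation}
\label{eq: dist}
B\subset B' \quad\Longrightarrow\quad \dist(B,B')\le \tfrac e2\,\bigl(\delta(B)-\delta(B')\bigr).
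\end{equation}

We normalize lengths of modules over a valuation ring $\sO\subset\sO_C$ so that $\sO/p$ has length $1$. Two standard facts will be used.

First, if $L'/L$ is a finite extension of complete discretely valued subfields of $C$, then $\delta(\sO_{L'}\otimes_{\sO_L}\sO_C)$ is the valuation of the different $\mathfrak{D}_{L'/L}$. This is also the length of $\Omega_{\sO_{L'}/\sO_L}$, because $\sO_{L'}$ is a complete intersection over $\sO_L$.

Second, if $H$ is a finite flat commutative group scheme over $\sO_C$, then $\deg H:=\delta(\sO(H))$ is the length of the module $\omega_H$ of invariant differentials. The degree is additive in exact sequences, and $\deg\mathcal{G}[p^m]=m\dim\mathcal{G}$ for a $p$-divisible group $\mathcal{G}$ (see \cite{fargues}).

\subsection{The definition}
Scholze and Weinstein \cite[Theorem B]{scholze-weinstein} prove that $p$-divisible groups over $\sO_C$ are equivalent to pairs $(T,W)$, where $T$ is a finite free $\Z_p$-module and $W\subset T\otimes C$ is a subspace. The pair attached to a group consists of its Tate module and its Lie algebra, embedded by the Hodge--Tate sequence.

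Let $X_\infty=\varprojlim X_n$, a $K$-torsor over $X$. A $C$-point of $X$ or of $X_\infty$ is \emph{integral} if its image in $X(C)$ comes from $\X(\sO_C)$. At an integral point $y\in X_\infty(C)$, the group $\cA_y[p^\infty]$ corresponds to a pair $(\Lambda,W_y)$. By \cite[Theorem 2.1.3]{caraiani-scholze}, some conjugate $\mu$ of the Hodge cocharacter acts with weight $1$ on $W_y$ and with weight $0$ on a complement. Put
$$
\fg=\Lie G_{\Q_p},\qquad \fg_\Lambda=\fg\cap\End(\Lambda),\qquad
\fs_y=\{\xi\in\fg_C \mid \xi V_C\subset W_y\}.
$$
Let $\fg^i\subset\fg_C$ be the weight spaces of $\mu$, and let $\dot\mu\in\fg^0$ be its derivative. The space $\fs_y$ is graded, contains $\fg^1$, and meets $\fg^{-1}$ trivially. An infinitesimal symplectic similitude that preserves two complementary Lagrangians and kills one of them is a scalar on the other. Hence
\begin{equation}
\label{eq: s}
\fs_y=\fg^1\oplus C\dot\mu,\qquad \dim\fs_y=d+1 .
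\end{equation}

\begin{defn}
The \emph{adjoint $p$-divisible group} $\cH_y$ is the $p$-divisible group over $\sO_C$ attached to the pair $(\fg_\Lambda,\fs_y)$.
\end{defn}

Its isomorphism class depends only on the image of $y$ in $X(C)$. By its Newton polygon we mean that of its special fiber. The space $\fg^1$ is familiar as the span of the geometric Sen operators of the tower \cite{camargo}, but we will not use Sen theory.

\subsection{Finite approximations}
Put $E_m=\fg_\Lambda/p^m\fg_\Lambda$, so that $\sO(\cH_y[p^m])$ is an order in $C^{E_m}$. For $m\le N$, we regard $C^{E_m}$ as a subring of $C^{E_N}$ through the reduction map.

Let $\cB=\uHom(\Lambda,\cA_y[p^\infty])$. This is the $p$-divisible group attached to the pair $(\End(\Lambda),\Hom(V_C,W_y))$, and there is a map $\cH_y\to\cB$ inducing the inclusion on Tate modules. Let $H_N$ be the closure of $E_N$ in $\cB[p^N]$. Following an idea of Tate \cite[Section 4.2]{tate}, we pass to the quotients $H_N/H_{N-m}$, and put
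$$
B_{N,m}(y)=\sO(H_N/H_{N-m})=\sO(H_N)\cap C^{E_m}.
$$

\begin{lem}
\label{lem: approx}
Let $y\in X_\infty(C)$ be integral.
\begin{list}{}{}
\item[$(1)$] We have $B_{N,m}(y)\subset\sO(\cH_y[p^m])$. There are $\epsilon_N\ge0$ with $\sum_N\epsilon_N<\infty$ such that
$$
\delta(B_{N,m}(y))=(d+1)m+\epsilon_{N-m+1}+\dots+\epsilon_N .
$$
In particular, $B_{N,m}(y)\to\sO(\cH_y[p^m])$ as $N\to\infty$.
\item[$(2)$] The order $\sO(\cH_y[p^m])$ is a continuous function of $y$, for the inverse limit of the $p$-adic topologies on the sets $X_n(C)$.
\end{list}
\end{lem}

\begin{proof}
The map $\cH_y[p^N]\to\cB[p^N]$ factors through $H_N$, so $\sO(H_N)\subset\sO(\cH_y[p^N])$. Intersecting with $C^{E_m}$ gives the inclusion in (1). Put
$$
\epsilon_N=\deg H_N-\deg H_{N-1}-(d+1).
$$
The formula in (1) follows from additivity, and the inclusion for $m=1$ shows that $\epsilon_N\ge0$.

A linear form $\chi:\End(\Lambda)\to\Z_p$ defines a homomorphism $\cB\to\mu_{p^\infty}$. Its derivative $d\chi\in\omega_\cB$ is the restriction of $\chi$ to $\Hom(V_C,W_y)$. If $\chi$ kills $\fg_\Lambda$, then this homomorphism is trivial on $H_N$. Let $Q$ be the quotient of $\omega_\cB$ by the elements $d\chi$ for all such $\chi$. Then $\omega_{H_N}$ is a quotient of $Q/p^NQ$. The module $Q$ is finitely presented, and $Q[1/p]$ is dual to $\fs_y$. So $Q$ is the sum of $\sO_C^{d+1}$ and a module of finite length, and $\deg H_N\le (d+1)N+O(1)$. Thus $\sum\epsilon_N<\infty$, and the convergence follows from \eqref{eq: dist}.

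For (2), choose an affine open of $\X$ through which the $\sO_C$-point $y$ factors. Over this open, choose finitely many module generators $f_i$ of the coordinate ring of $\uHom(\Lambda,\cA[p^N])$. Then $\sO(H_N)$ is spanned by the vectors $(f_i(\eta_N\circ\xi))_{\xi\in E_N}$, whose entries are continuous functions of the image of $y$ in $X_N(C)$. A lattice does not change under a small perturbation of a finite spanning set. So $B_{N,m}$ is constant near $y$. By \eqref{eq: dist} and (1), at every nearby point $y'$ the order $\sO(\cH_{y'}[p^m])$ is within distance
$$
\tfrac12\,\#E_m\cdot\bigl(\delta(B_{N,m}(y))-(d+1)m\bigr)
$$
of $B_{N,m}(y)$. This bound tends to $0$ as $N\to\infty$.
\end{proof}

\subsection{Fibers of the tower}
For $\ell\ge2$ we have $K_\ell=\exp(p^\ell\fg_\Lambda)$. If $N<\ell$, then $\exp(p^\ell\xi)\equiv1+p^\ell\xi$ modulo $p^{\ell+N}$, and $K_\ell/K_{\ell+N}\cong E_N$. We use $\xi\mapsto y\exp(p^\ell\xi)$ to identify $E_N$ with the fiber of $X_{\ell+N}\to X_\ell$ through the image of $y$.

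\begin{lem}
\label{lem: fiber}
Let $N<\ell$. Evaluate the regular functions on the $\sO_C$-scheme $\uHom(\Lambda,\cA_y[p^{\ell+N}])$ at the level structures of the points of this fiber. The resulting order in $C^{E_N}$ is $\sO(H_N)$.
\end{lem}

\begin{proof}
Let $\eta$ be the level structure at $y$. The level structure at the point $\xi$ is $\eta+p^\ell\eta\circ\xi$. So the closure of the fiber in $\cB[p^{\ell+N}]$ is the translate of $H_N$ by $\eta$.
\end{proof}

\section{Flatness}
\label{sec: flatness}

This section contains the proof of Theorem \ref{thm: newton}. We show that a splitting forces functions on $\X_n$ to generate, in the limit, the coordinate ring of $\cH_y[p^m]$. The valuations of such functions are concave along the radii of a disc, and this prevents the Newton polygon from jumping.

\subsection{Gauss points}
Let $x$ and $R$ be as in the introduction. Since $X$ is smooth, $x$ has a neighborhood that is a closed polydisc over a finite extension $k'$ of $k$. We shrink it until the generators of an affine neighborhood in $\X$ are congruent to constants modulo $p$. This gives a homomorphism
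$$
R\to\sO_{k'}\langle t_1,\dots,t_d\rangle ,
$$
through which we regard $\sO_C^d$ as a set of integral points of $X$, with $x$ at the origin. A \emph{Gauss point} is a point
$$
z_r=z+p^r\tau,\qquad z\in(p\sO_{\bar k})^d,\quad r\in\Z_{\ge0},
$$
or a lift of such a point to $X_\infty(C)$. If $f\in R[1/p]$ has the expansion $\sum_I a_I(t-z)^I$, then $v(f(z_r))=\min_I\,(v(a_I)+r|I|)$. Therefore:
\begin{equation}
\label{eq: concave}
\begin{gathered}
v(f(z_r))\text{ is a concave, non-decreasing function of }r,\\
\text{and its value at }r=1\text{ does not depend on }z.
\end{gathered}
\end{equation}

Let $\tilde R_n$ be the integral closure of $R$ in the coordinate ring of $X_n\times_\X\Spec R$. It is finite over $R$, the group $K$ acts on it, and it contains $R_n$ for every model of level $n$. Fix $m\ge1$, let $n$ be large, and put $\ell=n-m$. For $y\in X_\infty(C)$ above the polydisc, restrict the elements of $\tilde R_n$ to the fiber $E_m$ of $X_n\to X_\ell$. Their $\sO_C$-span is an order
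$$
S_n(y)\subset C^{E_m}.
$$

\begin{prop}
\label{prop: limit}
Suppose that the tower splits at $x$, by morphisms of levels $(n_i,n_i')$ with $n_i\to\infty$ and $n_i'-n_i\to\infty$. Then, for every $m$ and every Gauss point $y$,
$$
\lim_{i\to\infty}S_{n_i}(y)=\sO(\cH_y[p^m]).
$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm: newton} assuming Proposition \ref{prop: limit}]
Fix $m,a\ge1$, put $e=\#E_m$, and let $0\le j\le e$. For an order $B\subset C^{E_m}$, let $B^{[a]}$ be the ideal generated by $p$ and by the powers $f^{p^a}$ of the elements $f\in B$ with $f(0)=0$. It suffices to take $f$ in a spanning set of these elements, since the $p^a$-th power is additive modulo $p$. Let $\nu_j(B)$ be the least valuation of the determinant of $e$ vectors of $B$, at least $e-j$ of which lie in $B^{[a]}$. If $uB\subset B'$ with $u\in\sO_C$, then $u^{p^a+1}B^{[a]}\subset B'^{[a]}$. So $\nu_j$ is continuous. Define
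$$
\psi(y)=\nu_j(\sO(\cH_y[p^m]))-\nu(\sO(\cH_y[p^m]))\ \ge\ 0 .
$$
The second term is the constant $e(d+1)m/2$. We have $\psi(y)=0$ exactly when the image of $\sO(\cH_y[p^m])^{[a]}$ in the special fiber has dimension at least $e-j$. Equivalently, the kernel of the Frobenius power $F^a$ on the special fiber of $\cH_y[p^m]$ has order at most $j$.

We now describe $\nu_j(S_n(y))$. Consider vectors with entries in $\tilde R_n$, indexed by $\gamma\in K_\ell/K_n$. The order $S_n(y)$ is spanned by the values at $y$ of the vectors $(\gamma f)_\gamma$ with $f\in\tilde R_n$. The ideal $S_n(y)^{[a]}$ is spanned by the values of the vectors
$$
(p\cdot\gamma f')_\gamma\quad\text{and}\quad\bigl(\gamma f'\cdot(\gamma f-f)^{p^a}\bigr)_\gamma,\qquad f,f'\in\tilde R_n .
$$
Thus $\nu_j(S_n(y))=\inf_{f\in\Sigma}v(f(y))$, where $\Sigma\subset\tilde R_n$ is a set of determinants that does not depend on $y$. Since $K_\ell$ and $K_n$ are normal in $K$, the set $\Sigma$ is stable under $K$ up to sign. For $f\in\Sigma$, let $b_s\in R[1/p]$ be the $s$-th elementary symmetric function of the conjugates $\gamma f$, for $\gamma\in K/K_n$. Then
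$$
\min_{\gamma\in K/K_n} v\bigl((\gamma f)(y)\bigr)=\min_{s\ge1}\,v(b_s(y))/s .
$$
The properties \eqref{eq: concave} pass to infima, so they hold for $\nu_j(S_n(z_r))$. They also pass to pointwise limits, so by Proposition \ref{prop: limit} they hold for $\psi(z_r)$.

Since $\psi(z_0)\ge0$, we obtain
$$
\psi(z_1)\le\psi(z_r)\le r\,\psi(z_1)\qquad (r\ge1).
$$
The points $z_r$ converge to $z$. The maps $X_n\to X$ are finite \'etale, so suitable lifts converge in $X_\infty(C)$, and $\psi(z_r)\to\psi(z)$ by Lemma \ref{lem: approx} (2). Hence $\psi(z)=0$ if and only if $\psi(z_1)=0$. This last condition does not depend on $z$.

Letting $j$ vary, we see that for all $a$ and $m$ the order of $\ker F^a\cap\ker p^m$ in the special fiber of $\cH_z$ is independent of $z\in(p\sO_{\bar k})^d$. Let $\lambda_s$ be the slopes of $\cH_z$, with multiplicity. By the Dieudonn\'e--Manin classification, the logarithm to base $p$ of this order is $\sum_s\min(a\lambda_s,m)+O(1)$, uniformly in $a$ and $m$. So these orders determine the Newton polygon.
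\end{proof}

\subsection{Key argument}
We prove Proposition \ref{prop: limit} by placing $S_n(y)$ between two orders with the same limit. The lower bound is the only place where the splitting is used.

\begin{keylem}
Suppose that $R_n\to R_{n'}$ has an $R_n$-linear retraction. Let $\ell=n-m$, and let $N$ satisfy $m\le N<\ell$ and $\ell+N\le n'$. Then $B_{N,m}(y)\subset S_n(y)$ for every $y$ above the polydisc.
\end{keylem}

\begin{proof}
Let $E'$ be the fiber of $X_{n'}\to X_\ell$ through the image of $y$, so that we have surjections $E'\to E_N\to E_m$. Since $X_{n'}\to X_n$ is finite \'etale,
$$
C^{E'}=R_{n'}\otimes_{R_n}C^{E_m}.
$$
The retraction therefore induces a $C^{E_m}$-linear retraction $\sigma:C^{E'}\to C^{E_m}$. It carries the $\sO_C$-span of $R_{n'}$ into the $\sO_C$-span of $R_n$, and hence into $S_n(y)$.

The level structure $\eta_{\ell+N}=p^{n'-\ell-N}\eta_{n'}$ is defined over $R_{n'}$. By Lemma \ref{lem: fiber}, the span of $R_{n'}$ contains the pullback of $\sO(H_N)$. If $f\in B_{N,m}(y)=\sO(H_N)\cap C^{E_m}$, it follows that $f=\sigma(f)\in S_n(y)$.
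\end{proof}

For the upper bound, let $y$ be a Gauss point above $z_r$. Put $k_0=k'(z)$, and let $L\subset C$ be the completion of $k_0(\tau_1,\dots,\tau_d)$. This field is discretely valued, and $z_r\in\X(\sO_L)$. Let $L_n\subset C$ be the field of definition over $L$ of the image of $y$ in $X_n$. The fiber of $X_{\ell+m}\to X_\ell$ over $\Spec L_\ell$ is the spectrum of a product of copies of $L_{\ell+m}$. Take the integral closure of $\sO_{L_\ell}$ in this product, and tensor it over $\sO_{L_\ell}$ with $\sO_C$. We obtain an order $M_{\ell,m}(y)\subset C^{E_m}$ with
\begin{equation}
\label{eq: upper}
S_{\ell+m}(y)\subset M_{\ell,m}(y),\qquad \delta(M_{\ell,m}(y))=v(\mathfrak{D}_{L_{\ell+m}/L_\ell}).
\end{equation}

\begin{prop}
\label{prop: different}
At a Gauss point, $v(\mathfrak{D}_{L_n/L})\ge(d+1)n-O(1)$ as $n\to\infty$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop: limit} assuming Proposition \ref{prop: different}]
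Let $m\le N<\ell$. The scheme $\uHom(\Lambda,\cA[p^{\ell+N}])$ is finite over $\X$, so its regular functions take integral values on the fiber. By Lemma \ref{lem: fiber}, $\sO(H_N)\subset M_{\ell,N}(y)$. We have $M_{\ell,N}(y)\cap C^{E_m}=M_{\ell,m}(y)$, because $\sO_C$ is flat over $\sO_{L_\ell}$. Hence
$$
B_{N,m}(y)\subset M_{\ell,m}(y).
$$
Put $d_\ell=v(\mathfrak{D}_{L_{\ell+1}/L_\ell})$. Taking $m=1$ and $N=\ell-1$, we find that the numbers
$$
d+1+\epsilon_{\ell-1}-d_\ell
$$
are non-negative. Their partial sums are bounded, by Lemma \ref{lem: approx} (1) and Proposition \ref{prop: different}. So $d_\ell\to d+1$, and $\delta(M_{\ell,m}(y))\to(d+1)m$.

Now put $\ell_i=n_i-m$ and $N_i=\min(\ell_i-1,\,n_i'-\ell_i)$. Both tend to infinity. By the Key Lemma and \eqref{eq: upper},
$$
B_{N_i,m}(y)\subset S_{n_i}(y)\subset M_{\ell_i,m}(y).
$$
The values of $\delta$ on the two outer orders tend to $(d+1)m$, and the first order tends to $\sO(\cH_y[p^m])$. The result follows from \eqref{eq: dist}.
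\end{proof}

\subsection{The different}
Linear growth of the different in a $p$-adic Lie tower goes back to Tate \cite{tate} and Sen \cite{sen}. Related estimates for imperfect residue fields are due to T.~He \cite{he}. In our situation there is a direct argument with the Kodaira--Spencer map.

\begin{proof}[Proof of Proposition \ref{prop: different}]
The integers $c_1,c_2,c_3$ below do not depend on $n$. By the Weil pairing, $L_n$ contains $k_n=k_0(\mu_{p^{n-c_1}})$. The field $L'=Lk_n$ is the completion of $k_n(\tau)$, and $\sO_{L'}=\sO_L\otimes_{\sO_{k_0}}\sO_{k_n}$. So
$$
v(\mathfrak{D}_{L'/L})=v(\mathfrak{D}_{k_n/k_0})\ge n-O(1).
$$
It remains to show that $\Omega_{\sO_{L_n}/\sO_{L'}}$ has length at least $dn-O(1)$.

Put $S=\sO_{L_n}$, and let $\partial:S\to S$ be an $\sO_{k_n}$-linear derivation. Pull back $\cA_S$ along $1+\varepsilon\partial:S\to S[\varepsilon]/(\varepsilon^2)$. The Weil restriction of this deformation to $S$ is an extension $\mathcal{V}$ of $\cA_S$ by the vector group $\Lie\cA_S$. It is the push-out of the universal vector extension \cite{mazur-messing} along the Kodaira--Spencer map
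$$
\KS(\partial):\omega_{\cA_S^\vee}\to\Lie\cA_S .
$$
(Signs play no role here.) Every $p^n$-torsion point $P$ of $A_y$ is defined over $S$, and its pullback is a lift of $P$ to $\mathcal{V}(S)$ that is killed by $p^n$. Let $\tilde P$ be any lift of $P$ to the universal vector extension. Its image in $\mathcal{V}(S)$ differs from the torsion lift by an element of $\Lie\cA_S$. Therefore
$$
\KS(\partial)(p^n\tilde P)\in p^n\Lie\cA_S .
$$
The map $P\mapsto p^n\tilde P$ is the reduction modulo $p^n$ of the Hodge--Tate map $T_pA_y\to\omega_{\cA_y^\vee}$ (see \cite{coleman} and \cite[Section 5.1]{scholze-weinstein}). The image of the Hodge--Tate map spans $\omega_{\cA_y^\vee}$ after inverting $p$. It follows that $\KS(\partial)$ is divisible by $p^{n-c_2}$.

On the other hand, $\KS(\partial)=\sum_i\partial(\tau_i)\KS(\partial/\partial\tau_i)$. The maps $\KS(\partial/\partial\tau_i)$ are defined over $\sO_L$. They are linearly independent, because $X$ is unramified over the Siegel variety. So $\partial(\tau_i)\in p^{n-c_3}S$ for all $i$ and all $\partial$.

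The $p$-adic completion $\hat\Omega$ of $\Omega_{S/\sO_{k_n}}$ is a finitely generated $S$-module of rank $d$, and its dual is the module of derivations. We have shown that each $d\tau_i$ is divisible by $p^{n-c_3}$ in $\hat\Omega$ modulo torsion. Hence $\Omega_{S/\sO_{L'}}=\hat\Omega/(d\tau_1,\dots,d\tau_d)$ surjects onto $(S/p^{n-c_3})^d$.
\end{proof}

\section{Comparison with Drinfeld's case}
\label{sec: comparison}

It remains to decide when the Newton polygon of $\cH_z$ can be locally constant.

\begin{thm}
\label{thm: classification}
Suppose that, near each special point of $X$, the Newton polygon of $\cH_z$ is a constant function of $z\in X(\bar k)$. Then the datum is of Drinfeld type.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm: main} assuming Theorem \ref{thm: classification}]
Suppose that no integer $c$ has the stated property. Then there are locally split morphisms $\X_{n'}\to\X_n$ with $n$ and $n'-n$ arbitrarily large. A locally split inclusion of finite modules over a noetherian ring is split, so the tower splits at every point of $\X(\sO_{\bar k})$. By Theorems \ref{thm: newton} and \ref{thm: classification}, the datum is of Drinfeld type.
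\end{proof}

\subsection{Slopes}
From now on we work over $\Cp$. Let $U$ be a finite-dimensional $\Q_p$-vector space and $\fs\subset U_{\Cp}$ a subspace. Define the degree of a $\Q_p$-subspace $U'\subset U$ to be $\dim(U'_{\Cp}\cap\fs)$, and its slope to be its degree divided by its dimension. The pair $(U,\fs)$ then has a Harder--Narasimhan (HN) filtration. Its HN polygon is the concave hull of the points $(\dim U',\deg U')$, and each vertex is attained by a unique subspace.

We use the Fargues--Fontaine curve of $\Cp$ \cite{fargues-fontaine}. Write $\mathbb{K}$ for its function field and $\infty$ for its distinguished point. The completed local ring at $\infty$ is $B_\dR^+$, with uniformizer $t$. Let $\cE(U,\fs)$ be the vector bundle of sections of $U\otimes\sO$ that have at most a simple pole at $\infty$, with residue in $\fs$. If a $p$-divisible group corresponds to $(T,W)$, then $\cE(T[1/p],W)$ is the bundle attached to its isocrystal \cite[Proposition 5.1.6]{scholze-weinstein}. So the Newton polygon of $\cH_z$ is the HN polygon of the bundle $\cE(\fg,\fs_z)$.

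The next lemma is the argument by which Fargues and Fontaine prove that weakly admissible filtered isocrystals are admissible.

\begin{lem}
\label{lem: HN}
Suppose that $\fs$ is stable under an open subgroup $I$ of the inertia group of $\Q_p$, acting trivially on $U$. Then the HN filtration of $\cE(U,\fs)$ is induced by that of $(U,\fs)$, and the two polygons agree.
\end{lem}

\begin{proof}
The only closed point of the curve with finite $I$-orbit is $\infty$ \cite[Section 10.1]{fargues-fontaine}. A principal divisor has degree $0$, so an $I$-invariant rational function has no zeros or poles. Thus $\mathbb{K}^I=\Q_p$. The generic fiber of each step of the HN filtration of the bundle is an $I$-stable subspace of $U\otimes\mathbb{K}$. Its reduced echelon basis is $I$-invariant, so it equals $U'\otimes\mathbb{K}$ for some $U'\subset U$. Finally, for any $U'$, the saturated subbundle with generic fiber $U'\otimes\mathbb{K}$ has degree $\deg U'$.
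\end{proof}

\subsection{Special points}
Call a maximal torus of $G_{\Q_p}$ \emph{elliptic} if it is anisotropic modulo the center. Such tori exist \cite[Theorem 6.21]{platonov-rapinchuk}. Each of them is conjugate to $T_{\Q_p}$ for a maximal torus $T\subset G$ through which some point of $\cD$ factors. Indeed, choose regular elements in its Lie algebra and in that of a real maximal torus through which a point of $\cD$ factors. Then take $T$ to be the centralizer of a rational element close to both.

Such a torus gives a special point $x$, together with a lift to $X_\infty$ at which $T(\Q)$ acts on $V$ by quasi-isogenies. We call $x$ an \emph{elliptic special point}. The subspace $W_x$ is stable under $T$, so in \eqref{eq: s} we may take $\mu$ to be a cocharacter of $T$ over $\bar\Q_p$.

Let $\ft=\Lie T_{\Q_p}$. Let $\ft_\mu\subset\ft$ be the smallest $\Q_p$-subspace whose extension of scalars contains $\dot\mu$. Put $\rho=\dim\ft_\mu$, and choose a complement $\ft'$ of $\ft_\mu$ in $\ft$. Then
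\begin{equation}
\label{eq: decomposition}
\fg=\ft_\mu\oplus\ft'\oplus\bigoplus_O\fg_O,
\end{equation}
where $O$ runs over the Galois orbits of roots. By \eqref{eq: s}, this is a decomposition of the pair $(\fg,\fs_x)$. The summands are semistable, with respective slopes
$$
\frac1\rho,\qquad 0,\qquad \lambda_O=\frac{\#\{\alpha\in O \mid \langle\alpha,\mu\rangle=1\}}{\#O}.
$$
For $\ft_\mu$, this holds because proper subspaces have degree $0$. For $\fg_O$, it holds because the HN filtration is stable under $T(\Q_p)$, which acts irreducibly.

\begin{prop}
\label{prop: ideals}
Let $x$ be an elliptic special point, and suppose that the Newton polygon of $\cH_z$ is constant for $z\in X(\bar k)$ near $x$. Then the HN filtration of $(\fg,\fs_x)$ consists of ideals of $\fg$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm: classification} assuming Proposition \ref{prop: ideals}]
Choose an elliptic special point. For a simple ideal $\ff$ of $[\fg,\fg]$, let $\Phi_\ff$ be its set of roots over $\bar\Q_p$, and let $d_\ff$ be the number of $\alpha\in\Phi_\ff$ with $\langle\alpha,\mu\rangle=1$. Then $\sum d_\ff=d$. Call $\ff$ \emph{active} if $d_\ff>0$.

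Each step of the HN filtration either contains $\ff$ or meets it trivially. So all orbits $O\subset\Phi_\ff$ have the same slope $d_\ff/\#\Phi_\ff$, and the non-zero space $\ft\cap\ff$ enters the filtration at this slope. If $\ff$ is active, then \eqref{eq: decomposition} gives
\begin{equation}
\label{eq: slopes}
\ft\cap\ff\subset\ft_\mu,\qquad \lambda_O=\frac{d_\ff}{\#\Phi_\ff}=\frac1\rho\quad\text{for all }O\subset\Phi_\ff .
\end{equation}
The element $\dot\mu$ has non-zero trace on $V$, so $\ft_\mu\not\subset[\fg,\fg]$. Writing $\rk$ for the absolute rank, we get
\begin{equation}
\label{eq: rank}
\rho>\sum_{\ff\text{ active}}\rk\ff .
\end{equation}

Let $\ff$ be active, and let $h$ be the common Coxeter number of its geometric simple factors. Since $\#\Phi_\ff=h\rk\ff$, the last two formulas give $d_\ff<h$. The flag varieties of non-zero minuscule coweights have the following dimensions.
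$$
\begin{array}{c|cccccc}
 & A_r & B_r\ (r\ge2) & C_r\ (r\ge3) & D_r\ (r\ge4) & E_6 & E_7\\ \hline
\dim & j(r+1-j) & 2r-1 & \binom{r+1}{2} & 2r-2,\ \binom r2 & 16 & 27\\
h & r+1 & 2r & 2r & 2r-2 & 12 & 18
\end{array}
$$
Every dimension is at least $h-1\ge h/2$. So $\mu$ is non-trivial on exactly one geometric factor of $\ff$, and $d_\ff=h-1$. That factor is of type $A_r$ with $j\in\{1,r\}$, or of type $B_r$. Moreover $\rk\ff=\rho(h-1)/h\ge\rho/2$. By \eqref{eq: rank}, there is only one active ideal. The corresponding factor of $G^{\mathrm{ad}}_{\Q_p}$ has the form $\Res_{F/\Q_p}G'$ with $G'$ absolutely simple. Put $f=[F:\Q_p]$.

Suppose that $G'$ has type $B_r$. The short roots and the long roots form Galois-stable sets. Exactly one of the $2rf$ short roots pairs to $1$ with $\mu$, as do $2r-2$ of the $2r(r-1)f$ long roots. These proportions differ, contradicting \eqref{eq: slopes}.

Suppose that $G'$ is an outer form of type $A_r$, so that $r\ge2$. Over a $p$-adic field, such a group is the projective unitary group of a hermitian space. An orthogonal basis gives an anisotropic maximal torus, on whose roots the Galois group of $F$ acts through $\pm1$. Choose a new elliptic special point whose torus has this component. Then each orbit $O\subset\Phi_\ff$ meets each geometric factor in a pair $\pm\alpha$. Since $r\ge2$, some root of the factor that carries $\mu$ is orthogonal to $\mu$. Its orbit has slope $0$, contradicting \eqref{eq: slopes}.

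Thus $G'$ is an inner form of $\mathrm{PGL}_{r+1}$, the flag variety is $\mathbb{P}^r$, and $r=d$.
\end{proof}

\subsection{Moving the special point}
We prove Proposition \ref{prop: ideals} by expressing $\cE(\fg,\fs_z)$ in terms of the Hodge filtration of $A_z$, which moves freely as $z$ varies.

For $z$ near $x$, all the $\cA_z$ have the same special fiber. Let $\mathbb{D}$ be its covariant isocrystal over $\breve\Q_p$. The Hodge filtration of $A_z$ is a subspace $\Fil_z$ of $H_1^\dR(A_z)\otimes\Cp=\mathbb{D}_{\Cp}$. We recall three facts.
\begin{list}{}{}
\item[(a)] These identifications with $\mathbb{D}_{\Cp}$ are horizontal for the Gauss--Manin connection \cite{berthelot-ogus}.
\item[(b)] The de Rham realizations of the tensors defining $G$ are horizontal. They therefore define a subgroup $G_\dR\subset\mathrm{GL}(\mathbb{D}_{\Cp})$ that does not depend on $z$. The map $z\mapsto\Fil_z$ is a local analytic isomorphism from $X(\Cp)$ to the flag variety $G_\dR\cdot\Fil_x$. This expresses the Kodaira--Spencer isomorphism for the standard principal bundle of $X$ (see \cite[Chapter III]{milne}).
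\item[(c)] For $z\in X(\bar\Q)$, the $p$-adic comparison isomorphism takes the \'etale realizations of these tensors to the de Rham realizations. This is the theorem of Blasius and Wintenberger \cite{blasius}.
\end{list}

\begin{proof}[Proof of Proposition \ref{prop: ideals}]
There are three steps.

\textbf{A constant Lie algebra.} Let $z\in X(\bar\Q)$ be near $x$. The Galois subrepresentation $\fg\subset\End(V_pA_z)$ corresponds to a sub-isocrystal $\mathbb{M}\subset\End(\mathbb{D})$. By (c), $\mathbb{M}_{\Cp}=\Lie G_\dR$. So $\mathbb{M}$ does not depend on $z$.

We compute the slopes of $\mathbb{M}$ at $x$. There, an open subgroup of the Galois group acts through the centralizer $T(\Q_p)$ of $T(\Q)$. It acts trivially on $\ft$. Each $\fg_O$ is a line over the field generated by the action of $T(\Q_p)$, so its isocrystal is isoclinic. Up to sign, the slope is the average of the Hodge--Tate weights $\langle\alpha,\mu\rangle$ for $\alpha\in O$. This average is $0$, since $\sum_{\alpha\in O}\alpha$ is a rational character of an anisotropic torus. Hence
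$$
\mathbb{M}=\fj\otimes\breve\Q_p,\qquad \fj=\mathbb{M}^{\varphi=1},
$$
where $\fj$ is a reductive Lie algebra over $\Q_p$. For $z\in X(\Cp)$ near $x$, put
$$
\fs'_z=\{\xi\in\fj_{\Cp} \mid \xi\Fil_z=0\}.
$$

\textbf{Two descriptions of one bundle.} Let $z\in X(\bar\Q)$ be near $x$. Away from $\infty$, the crystalline comparison identifies the bundles of Lie algebras $\fg\otimes\sO$ and $\fj\otimes\sO$. We claim that
\begin{equation}
\label{eq: two}
\cE(\fg,\fs_z)=\cE(\fj,\fs'_z).
\end{equation}
The lattices $\hat V=V\otimes B_\dR^+$ and $\hat{\mathbb{D}}=\mathbb{D}\otimes B_\dR^+$ satisfy
$$
t\hat{\mathbb{D}}\subset\hat V\subset\hat{\mathbb{D}},\qquad
t\hat{\mathbb{D}}/t\hat V=W_z,\qquad \hat V/t\hat{\mathbb{D}}=\Fil_z .
$$
For $\xi\in\fg\otimes B_\dR=\fj\otimes B_\dR$, consider the condition $\xi\hat V\subset\hat{\mathbb{D}}$. It says that $t\xi$ preserves $\hat V$ and has image in $W_z$ modulo $t$. It also says that $t\xi$ preserves $\hat{\mathbb{D}}$ and kills $\Fil_z$ modulo $t$. So the two sides of \eqref{eq: two} have the same completion at $\infty$, which proves the claim.

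The subspace $\Fil_z$ is defined over a finite extension of $\breve\Q_p$. By Lemma \ref{lem: HN} and \eqref{eq: two}, the Newton polygon of $\cH_z$ is the HN polygon of $(\fj,\fs'_z)$.

\textbf{The generic polygon.} Let $J$ be the connected group over $\Q_p$ of inner automorphisms of $\fj$. By (b), each $\fs'_z$ lies in the orbit $J(\Cp)\fs'_x$. Moreover, as $z$ runs over any neighborhood of $x$, we obtain $u\fs'_x$ for all $u$ close to $1$.

Let $k''\subset\Cp$ be a finitely generated extension of $\Q_p$ over which $\fs'_x$ is defined. The field $\Cp$ has infinite transcendence degree over $k''$. So we can choose $u$ arbitrarily close to $1$ and lying over the generic point of $J_{k''}$. For $\gamma\in J(\Q_p)$, the element $\gamma u$ is also generic. Hence $u\fs'_x$ and $\gamma u\fs'_x$ define the same degree function on the subspaces of $\fj$. The HN filtration $(\mathfrak{a}_i)$ of $(\fj,u\fs'_x)$ is therefore stable under $J(\Q_p)$, and so consists of ideals. Call its polygon $P$.

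An ideal has the same degree at every point of the orbit $J(\Cp)\fs'_x$. So each polygon on the orbit lies on or above $P$. The Grassmannians of $\fj$ over $\Q_p$ are compact, so lying on or below $P$ is an open condition. Since $X(\bar\Q)$ is dense in $X(\Cp)$, there are points $z\in X(\bar\Q)$ arbitrarily close to $x$ at which the polygon is $P$.

By hypothesis, the polygon at $x$ is then $P$ as well. The ideals $\mathfrak{a}_i$ attain its vertices, so they form the HN filtration of $(\fj,\fs'_x)$. Now apply Lemma \ref{lem: HN} to both sides of \eqref{eq: two} at $x$, noting that $\fs_x$ is defined over $\bar\Q_p$. The steps of the HN filtration of $(\fg,\fs_x)$ become the ideals $\mathfrak{a}_i\otimes\mathbb{K}$ after tensoring with $\mathbb{K}$. So they are ideals of $\fg$.
\end{proof}

\subsection{Examples}
\label{subsec: examples}
We end with two examples that mark the limits of Theorem \ref{thm: main}.

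\begin{exmp}
Let $F$ be any $p$-adic field and let $d\ge1$. Harris and Taylor construct Shimura varieties of Drinfeld type with $\Delta=M_{d+1}(F)$, together with proper regular models that have finite flat transition maps \cite[Section III.4]{harris-taylor}. Their level is maximal on the similitude factor, and imposing level $p^n$ there amounts to adjoining $\mu_{p^n}$. Over the maximal unramified extension of $F$, the fields of constants of their varieties of level $p^n$ already contain the Lubin--Tate extension of level $p^n$, and hence $\mu_{p^n}$. So the normalization in the extra level is \'etale, and properties 1) and 2) are retained. Thus none of the quasi-split adjoint types allowed by Theorem \ref{thm: main} can be excluded.
\end{exmp}

\begin{exmp}
Let $G$ be the group of pairs in $\mathrm{GL}_2\times\mathrm{GL}_2$ with equal determinant. Let $Y$ be a modular curve with good reduction, and let $Y_n$ be its Katz--Mazur model of level $p^n$. Then $X$ has a smooth model $\X$ that is a union of components of $Y\times Y$. The part of
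$$
Y_n\times_{\Z_p[\zeta_{p^n}]}Y_n
$$
lying over $\X$ is a model $\X_n$ of level $n$. It is a local complete intersection and is finite over $\X$, so it is flat over $\X$ for every $n$. But the datum is not of Drinfeld type. So $\X_{n'}\to\X_n$ is not flat when $n$ and $n'-n$ are large.
\end{exmp}

Wake \cite{wake} works with the larger covers $\Isom_X(\Lambda/p^n\Lambda,A[p^n])$, which are disjoint unions of copies of $X_n$. These do have flat towers after a blow-up of $\X$: flatten the closure of the cover of level $p$ \cite{raynaud-gruson}, and take its inverse images under multiplication by powers of $p$. Outside Drinfeld type, Theorem \ref{thm: main} shows that only finitely many layers of such a tower can be normal.

\end{document}
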